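\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vbl}{vbl}

\title{Near-Ramanujan Local Lifts of High Dimensional Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local lifts, introduced by Ben Yaacov, Dikstein and Maor, double the number of vertices of a $k$-dimensional complex and keep the degree $d$ of its $(k-1)$-faces fixed. The expansion of the lift is governed by one signing of the top faces, which must be good for all links at once.

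We give a randomized polynomial time algorithm that finds, for every complex, a signing under which each link of codimension two has norm at most
\[
2\sqrt d+O\bigl(\log d+\sqrt{\log k}\bigr).
\]
Thus every regular $\lambda$-high dimensional expander is the base of a tower of local lifts with expansion $\max\{\lambda,(2+o(1))/\sqrt d\}$, provided that $\log k=o(d)$. The constant $2$ is optimal. We also show that the optimal bound has order $\sqrt d+\min\{d,\sqrt{\log k}\}$ for all $k$ and $d$, and that exactly Ramanujan local lifts need not exist.

The result is new already for graphs, where the best known bound was $\sqrt{5(d-1)}$. For graphs we further prove that the bound $2\sqrt{d-1}$ conjectured by Bilu and Linial, which was recently refuted, holds up to an additive $O(1/\sqrt d)$.
\end{abstract}

\section{Introduction}

Repeated $2$-lifting is one of the simplest ways to build expander graphs. A $2$-lift is described by a signing of the edges, and its new eigenvalues are those of the signed adjacency matrix. Bilu and Linial \cite{BL06} showed that every $d$-regular graph has a signing of norm $O(\sqrt{d\log^3 d})$, and conjectured that the Ramanujan bound $2\sqrt{d-1}$ can be reached.

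High dimensional expanders (HDXs) are much harder to build, and the standard sparse constructions are algebraic \cite{LSV05,KO18}. Ben Yaacov, Dikstein and Maor \cite{BDM24} carried the lifting method over to complexes. Their \emph{local lifts} give an elementary construction of HDXs in which the faces of codimension one have bounded degree. The expansion they obtain is off by logarithmic factors, and they ask whether local lifts can be Ramanujan. In this paper we show that this is possible asymptotically, and that it is in general impossible exactly.

\subsection{Preliminaries on High Dimensional Expanders}

All complexes are finite and pure. We write $X(j)$ for the set of faces with $j+1$ vertices, and $X_\sigma=\{\tau\setminus\sigma:\sigma\subseteq\tau\in X\}$ for the link of $\sigma$. The degree of a $j$-face is the number of $(j+1)$-faces containing it. A $k$-dimensional complex is $(d_0,\dots,d_{k-1})$-regular if all $j$-faces have degree $d_j$. It is a \emph{$\lambda$-two sided HDX} if, for every face $\sigma$ of dimension at most $k-2$ (including $\emptyset$), the nontrivial eigenvalues of the random walk on the $1$-skeleton of $X_\sigma$ lie in $[-\lambda,\lambda]$. It is a \emph{$\lambda$-one sided HDX} if they are at most $\lambda$.

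Let $f:X(k)\to\{\pm1\}$. The \emph{$f$-local lift} $\widehat X$ has vertex set $X(0)\times\{\pm1\}$. Its $k$-faces are the sets $\{(v_0,j_0),\dots,(v_k,j_k)\}$ with $\tau=\{v_0,\dots,v_k\}\in X(k)$ and $j_0\cdots j_k=f(\tau)$. For $\sigma\in X(k-2)$ the link $X_\sigma$ is a graph. We denote by $A^f_\sigma$ its \emph{unnormalized} signed adjacency matrix, which has the entry $f(\sigma\cup\{u,v\})$ at the edge $uv$. The new eigenvalues in the links of $\widehat X$ come from these matrices.

\subsection{Our Results}

The main theorem of \cite{BDM24} (Theorems 1.2 and 5.2 there) turns a regular $\lambda$-two sided HDX with $d_{k-1}=d$ into a tower of local lifts with expansion
\[
O\Bigl(\max\Bigl\{\lambda\bigl(1+\log\tfrac1\lambda\bigr),\ \sqrt{\log^3 d/d}\Bigr\}\Bigr).
\]
It assumes that the complex is \emph{nice}, a condition which implies $\binom{k+1}{2}\le d_{k-2}^{\,4\log d}$. Our main result has no such hypothesis, loses nothing in $\lambda$, and has the optimal leading constant.

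\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following guarantee. The input is a $k$-dimensional $(d_0,\dots,d_{k-2},d)$-regular $\lambda$-two sided (resp.\ one sided) HDX $X_0$ with $d\ge2$, and an integer $i\ge1$. In expected time polynomial in the size of its output, the algorithm returns complexes $X_1,\dots,X_i$, each a local lift of the previous one. The complex $X_i$ is a $(2^id_0,\dots,2^id_{k-2},d)$-regular $\lambda'$-two sided (resp.\ one sided) HDX, where
\begin{equation}\label{eq:main}
\lambda'=\max\Bigl\{\lambda,\ \frac{2}{\sqrt d}+C\,\frac{\log d+\sqrt{\log k}}{d}\Bigr\}.
\end{equation}
If $k\ge2$ and $\binom{k+1}{2}\le d_{k-2}^{\,4\log d}$, one can alternatively obtain $\lambda'=C(\lambda+d^{-1/2})$.
\end{theorem}

The links of codimension two in $X_i$ are $d$-regular graphs whose size grows with $i$. So the Alon--Boppana bound \cite{Nil91} forces $\lambda'\ge 2\sqrt{d-1}/d-o_i(1)$. The last sentence of the theorem is of interest only when $k$ is exponential in $d$. With it, the theorem improves on the bound above in the whole range of parameters.

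The signings that we find do not rely on regularity or on expansion. Define
\[
R_k(d)=\sup_X\ \min_{f}\ \max_{\sigma\in X(k-2)}\norm{A^f_\sigma},
\]
where $X$ ranges over the $k$-dimensional complexes whose $(k-1)$-faces have degree at most $d$.

\begin{theorem}\label{thm:R}
For all $k\ge1$ and $d\ge2$, with absolute implied constants,
\[
2\sqrt{d-1}\le R_k(d)\le 2\sqrt d+O\bigl(\log d+\sqrt{\log k}\bigr)
\quad\text{and}\quad
R_k(d)=\Theta\bigl(\sqrt d+\min\{d,\sqrt{\log k}\}\bigr).
\]
\end{theorem}

In particular $R_k(d)=(2+o(1))\sqrt d$ when $\log k=o(d)$, and this fails once $\log k$ is a large constant multiple of $d$. Some dependence on $k$ is needed even for complexes all of whose links are complete graphs.

\begin{proposition}\label{prop:complete}
For every $d\ge3$ and all large enough $k$, every local lift of the complete $k$-dimensional complex on $k+d$ vertices has a disconnected link of codimension two.
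\end{proposition}

Hence a regular HDX with Ramanujan links need not have a Ramanujan local lift. Finally, when $k=1$ a separate argument makes the error term tend to zero.

\begin{theorem}\label{thm:graphs}
Every graph of maximum degree at most $d\ge 2$ has a signing of norm at most $2\sqrt d+O(1/\sqrt d)$. Consequently $R_1(d)=2\sqrt{d-1}+O(1/\sqrt d)$.
\end{theorem}

\subsection{Comparing to Earlier Bounds}

For graphs, Marcus, Spielman and Srivastava \cite{MSS15} proved that the \emph{largest} eigenvalue can be kept below $2\sqrt{d-1}$. This settles the bipartite case. The two sided conjecture was refuted by Xu \cite{Xu26} for $d=3$ and by Beiruty \cite{Bei26a} for all $d\ge3$. In the bound $R_1(d)\le c\sqrt{d-1}$, the constant went down from $2\sqrt2$ \cite{RS21} to $(3+\sqrt5)/2$ \cite{LZ26}, to $1+\sqrt2$ \cite{Bei26a}, and most recently to $\sqrt5$ \cite{Bei26b}. Our theorems give $c=2+o(1)$.

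For complexes, \cite[Theorem 4.2]{BDM24} gives the bound $O(k\sqrt{d\log^3d})$ in the regular case. The best bound known to us follows from Kathuria's higher rank Kadison--Singer theorem \cite{Kat26}. Associate with a top face the direct sum of the matrices $(e_u\pm e_v)(e_u\pm e_v)^\tp/2d$, over both signs and over the link edges $uv$ that the face defines. That theorem then gives $R_k(d)=O(\sqrt{d\log 2k})$, with a large constant. Theorem~\ref{thm:R} replaces the product $d\log k$ by the sum $d+\log k$, and it identifies the leading constant.

\subsection{The Construction}

We start from a random signing and repair its flaws one at a time. The flaws live on balls in the links, at a sequence of doubling radii.

At the smallest radius we require the norm of each ball to be at most roughly $2\sqrt d$, even after a loop of weight $\sqrt d$ is placed at its center. A comparison with a Gaussian matrix shows that this fails so rarely that it suffices to resample the ball. The same approach cannot work at large radii, since for fixed $d$ a huge ball may well contain a bad spot.

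We therefore call a large ball flawed only if it has an outlying eigenvalue \emph{although all smaller balls inside it are fine}. The loop condition then implies that outliers contract. Namely, if we resample the edges at a vertex $v$, the expected spectral mass of the outliers at $v$ is smaller by a fixed factor than its average over the neighbors of $v$ in the graph without $v$. The repair follows this mass along a self-avoiding walk and resamples the edges at the vertices it visits. Its gain is exponential in the length of the walk, while the number of resampled signs is only linear in it. This is enough for a local lemma, in which the dimension enters only through the number $\binom{k+1}2$ of links that share a sign.

\subsection{Related Work}

\paragraph{Signings.} Bilu and Linial \cite{BL06} already used the local lemma, and the idea that good behavior on small sets lets a random signing take care of large ones. Mohanty, O'Donnell and Paredes \cite{MOP20} proved a near-Ramanujan statement of this kind for graphs that are almost trees up to a radius growing with their size. Jadbabaie, Saberi and Sra \cite{JSS26} introduced an algorithm that inserts and deletes vertices according to determinantal weights, which was developed further in \cite{Bei26a,Bei26b}. Our proof of Theorem~\ref{thm:graphs} builds on their weights. Powers of determinants also appear in \cite{AS26}. What we add there is a separate vertex set for each end of the spectrum, and a Gaussian comparison that decouples the two ends.

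\paragraph{Probabilistic tools.} Lemma~\ref{lem:lll} is a simple instance of the analysis of resampling algorithms in \cite{MT10,AI16,AIS19}. Lemma~\ref{lem:compare} follows the moment comparison of Bandeira and van Handel \cite{BvH16}. Lemma~\ref{lem:goe} is a version, with a loop, of a tail bound of Ledoux and Rider \cite{LR10}. The lower bound uses hypergraph containers in the manner of Nenadov and Steger \cite{NS16}.

\subsection{Open Questions}

\paragraph{The second order term.} We do not know whether the term $\log d$ is needed for $k\ge2$. Is $R_k(d)=2\sqrt d+o(1)$ for each fixed $k$?

\paragraph{Derandomization.} Our algorithm is randomized, and Theorem~\ref{thm:graphs} is only existential. The deterministic algorithms of \cite{BDM24,Kat26,Bei26b} give weaker bounds. Can \eqref{eq:main} be reached deterministically?

\subsubsection*{Organization of This Paper}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:families} reduces Theorem~\ref{thm:main} to two lemmas, which are proved in Sections~\ref{sec:small} and~\ref{sec:large}. The lower bounds are in Section~\ref{sec:lower}, and Theorem~\ref{thm:graphs} is proved in Section~\ref{sec:graphs}.

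\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. For a symmetric matrix $A$, we denote by $A[S]$ the principal submatrix on $S$, and we put $E_v=e_ve_v^\tp$. The \emph{spectral measure} of a vector $b$ with respect to $A$ is the measure $\nu$ with $\int p\,d\nu=b^\tp p(A)b$ for all polynomials $p$. Its total mass is $\norm b^2$. The Chebyshev polynomial $T_m$ is bounded by $1$ in absolute value on $[-1,1]$, is increasing on $[1,\infty)$, is odd for odd $m$, and satisfies $T_m(1+\gamma)\ge\frac12(1+\sqrt{2\gamma})^m$ for $\gamma\ge0$.

\subsection{Local Lifts}

\begin{fact}[{\cite[Section 3]{BDM24}}]\label{fact:lift}
Let $X$ be $(d_0,\dots,d_{k-2},d)$-regular. Its $f$-local lift is $(2d_0,\dots,2d_{k-2},d)$-regular. Let $\hat\sigma$ be a face of the lift lying above $\sigma$.
\begin{enumerate}
\item If $\dim\sigma<k-2$, the random walk on the link of $\hat\sigma$ has the same nonzero eigenvalues as the walk on $X_\sigma$.
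\item If $\dim\sigma=k-2$, the link of $\hat\sigma$ is the $2$-lift of $X_\sigma$ given by the signed matrix $\varepsilon A^f_\sigma$, where $\varepsilon$ is the product of the signs in $\hat\sigma$. Its walk has the eigenvalues of the walk on $X_\sigma$, together with those of $\varepsilon A_\sigma^f/d$.
\end{enumerate}
\end{fact}

\subsection{Gaussian Matrices}

Let $W$ be a symmetric $d\times d$ matrix whose entries on and above the diagonal are independent centered Gaussians, of variance $2$ on the diagonal and $1$ off it.

\begin{fact}\label{fact:goe}
\begin{enumerate}
\item {\rm\cite[Theorem II.11]{DS01}} For $a\ge0$ we have $\Pr[\lmax(W)>2\sqrt d+a]\le e^{-a^2/4}$.
\item {\rm\cite{Tro84,DE02}} An orthogonal change of basis that fixes $e_1$ turns $W$ into a tridiagonal matrix with independent diagonal entries $\alpha_1,\dots,\alpha_d\sim N(0,2)$ and off-diagonal entries $\beta_1,\dots,\beta_{d-1}$, where $\beta_j^2\sim\chi^2_{d-j}$.
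\end{enumerate}
\end{fact}

\subsection{A Local Lemma with Repairs}

Let $I$ be a finite set of variables. A \emph{flaw} is a nonempty set $F\subseteq\{\pm1\}^I$, given with a nonempty set $\vbl(F)$ of variables that determine whether $s\in F$. A \emph{repair} of $F$ is a randomized procedure that maps $s\in F$ to a label $\pi$ and a new state $s'$. The label determines a nonempty set $I_\pi\subseteq\vbl(F)$ outside of which $s'$ agrees with $s$. The \emph{size} of the repair is $m_F=\max_\pi|I_\pi|$, and its \emph{cost} is
\[
\gamma_F=\sum_\pi\gamma_\pi,\qquad\text{where}\quad\gamma_\pi=\max_{s'}\sum_{s\in F}\Pr[s\mapsto(\pi,s')].
\]
For example, resampling all of $\vbl(F)$ is a repair with one label, and its cost is the probability of $F$ under the uniform distribution.

\begin{lemma}\label{lem:lll}
Suppose that finitely many flaws are given with repairs and with weights $\psi_F>0$. Assume that for some $\delta>0$,
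\[
\sum_{F:\,a\in\vbl(F)}\psi_F\le\delta\quad\text{for all }a\in I,\qquad\qquad 2\gamma_Fe^{\delta m_F}\le\psi_F\quad\text{for all }F.
\]
Then a state with no flaw can be found using at most $2\delta|I|$ repairs in expectation.
\end{lemma}

\begin{proof}
Start with a uniform $s$ and with the list $U$ of all flaws. In each step, remove from $U$ its first flaw $F$ in some fixed order. If $s\in F$, repair it, and add to $U$ every flaw $F'$ such that $\vbl(F')$ meets $I_\pi$. Every flaw that contains the current state is in $U$, so we are done when $U$ is empty.

A \emph{history} $H$ records for each step the label of the repair, or the fact that none was needed. It determines the current list $U_H$. By induction and the definition of $\gamma_\pi$, the probability of seeing $H$ and being in a given state is at most $2^{-|I|}\prod_{\pi\in H}\gamma_\pi$. So $\Pr[H]\le\prod_{\pi\in H}\gamma_\pi$.

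Put $\Psi(U)=\prod_{F\in U}(1+\psi_F)$ and give $H$ the weight $\Psi(U_H)\prod_{\pi\in H}2\gamma_\pi$. If $F$ is the first flaw in $U_H$, the total weight of the one step extensions of $H$ is at most the weight of $H$ times
\[
\frac{1+2\gamma_Fe^{\delta m_F}}{1+\psi_F}\le1.
\]
The empty history has weight at most $e^{\delta|I|}$. Hence the number $M$ of repairs made in any fixed number of steps satisfies $\E\,2^M\le e^{\delta|I|}$. Jensen's inequality and monotone convergence finish the proof.
\end{proof}

\section{Families of HDXs via Simultaneous Signings}\label{sec:families}

We use only one property of the links, namely that few of them share any given sign.

\begin{definition}
A \emph{$(d,\kappa)$-system} is a finite collection of simple graphs of maximum degree at most $d$, whose edges are labeled by variables from a set $I$. The edges of one graph have distinct labels, and each variable is used at most $\kappa$ times in total. A signing $s\in\{\pm1\}^I$ gives each graph $G$ a signed adjacency matrix $A_G$.
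\end{definition}

\begin{theorem}\label{thm:system}
There is a randomized algorithm that, given a $(d,\kappa)$-system with $d\ge2$, finds in expected polynomial time a signing for which all graphs $G$ of the system satisfy
\[
\norm{A_G}\le2\sqrt d+O\bigl(\log d+\sqrt{\log\kappa}\bigr).
\]
\end{theorem}

\begin{proof}[Proof of \eqref{eq:main} and of the upper bounds in Theorem~\ref{thm:R}, assuming Theorem~\ref{thm:system}]
Label the edge $uv$ of the link $X_\sigma$, for $\sigma\in X(k-2)$, by the top face $\sigma\cup\{u,v\}$. This gives a $(d,\kappa)$-system with $\kappa=\binom{k+1}2\le k^2$. Together with the trivial bound $R_k(d)\le d$, this proves the upper bounds in Theorem~\ref{thm:R}. For \eqref{eq:main}, apply Theorem~\ref{thm:system} to $X_0,X_1,\dots$ in turn. By Fact~\ref{fact:lift}, the parameters $d$ and $k$ do not change, and every new eigenvalue is at most the second term of \eqref{eq:main} in absolute value.
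\end{proof}

\subsection{Proof Outline of Theorem~\ref{thm:system}}\label{sec:outline}

\paragraph{Parameters.} In this subsection and in Sections~\ref{sec:small} and~\ref{sec:large}, $d$ is a perfect square and $t$ is an integer with $C_1\le t\le d$, where $C_1\ge200$ is a large absolute constant. We aim for the bound $2\sqrt d+3t$. Put
\[
\omega=\sqrt{\frac{t}{t+\sqrt d}},\qquad D=\max\bigl\{d,\lceil\sqrt{\ln\kappa}\,\rceil\bigr\},\qquad \ell=2\Bigl\lceil\frac{100\ln D}{\omega}\Bigr\rceil.
\]
Note that $2/d\le\omega^2<1$. For $j\ge0$, the radius, the threshold and the walk length at scale $j$ are
\[
\ell_j=2^j\ell,\qquad r_j=2\sqrt d+3t-2^{1-j}t,\qquad J_j=2^jD^4.
\]
Let $B_j(y)$ be the ball of radius $\ell_j$ around a vertex $y$ in its graph $G$. It spans at most $N_j=d^{2\ell_j}$ vertices and at most $N_j$ edges.

\begin{definition}
A set $S\subseteq V(G)$ is \emph{$i$-good} for a signing if for all $y\in V(G)$ and $\eta\in\{\pm1\}$,
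\[
\bigl(\eta A_G+\sqrt d\,E_y\bigr)[S\cap B_0(y)]\preceq r_0I
\qquad\text{and}\qquad
\eta A_G[S\cap B_j(y)]\preceq r_jI\quad(1\le j\le i).
\]
\end{definition}

This property depends only on the signs inside $S$, and it passes to subsets of $S$. It implies $\norm{A_G[S\cap B_j(y)]}\le r_j$ for all $0\le j\le i$.

\paragraph{The flaws.} For every graph $G$, vertex $y$ and sign $\eta$ we have the following flaws. The variables of each are the labels inside its ball, and events that never occur are discarded.
\begin{itemize}
\item Scale $0$: $\lmax\bigl((\eta A_G+\sqrt d\,E_y)[B_0(y)]\bigr)>r_0$.
\item Scale $i+1$: the ball $B_{i+1}(y)$ is $i$-good, and $\lmax(\eta A_G[B_{i+1}(y)])>r_{i+1}$.
\end{itemize}
We stop at the first scale $j^*$ whose radius is at least the number of vertices of every graph. If a signing has no flaw, then by induction each $V(G)$ is $j^*$-good. The balls at scale $j^*$ are connected components, so $\norm{A_G}\le r_{j^*}<2\sqrt d+3t$.

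The two kinds of flaws are handled by the following two lemmas.

\begin{lemma}\label{lem:small}
Let $A$ be a uniformly random signing of a graph with $N$ vertices and maximum degree at most $d$, and let $y$ be a vertex. Then
\[
\Pr\bigl[\norm{A+\sqrt d\,E_y}>2\sqrt d+t\bigr]\le6Nd^3\exp\Bigl(-\frac{t^2}{1600\,\omega}\Bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:large}
Every flaw of scale $i+1$ has a repair of size at most $dJ_i$ and cost at most $N_{i+1}e^{-J_i/d}$, which runs in expected polynomial time.
\end{lemma}

\subsection{Concluding Theorems~\ref{thm:system} and~\ref{thm:main}}

\begin{proposition}\label{prop:reduce}
Suppose that every flaw of scale $0$ has probability at most $1/(8e\kappa N_0^2)$. Then a signing with $\norm{A_G}<2\sqrt d+3t$ for all $G$ can be found in expected polynomial time.
\end{proposition}

\begin{proof}
Give each flaw of scale $j$ the weight $\psi_j=2^{-j}/(4\kappa N_jN_0)$. A variable belongs to at most $2\kappa N_j$ flaws of scale $j$, so the first condition of Lemma~\ref{lem:lll} holds with $\delta=1/N_0$.

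We repair a flaw of scale $0$ by resampling its variables. This has size at most $N_0$, so the second condition follows from the hypothesis. For a flaw of scale $i+1$ we use Lemma~\ref{lem:large}. Since $N_0\ge2d^2$,
\[
2\gamma_Fe^{\delta m_F}\le2N_{i+1}e^{-J_i/(2d)}\le2N_{i+1}\exp(-2^{i-1}D^3).
\]
This is at most $\psi_{i+1}$, because $\ln(2^{i+4}\kappa N_{i+1}^2N_0)=O(2^iD^2)$ and $D\ge C_1$ is large.

There are polynomially many flaws. Each is tested by comparing eigenvalues of integer matrices with rational numbers, which takes polynomial time. Lemma~\ref{lem:lll} now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Rounding $d$ up to a square changes the bound by $O(1)$. Let $t=\lceil C_0(\ln d+\sqrt{\ln\kappa})\rceil$ for a large constant $C_0$. If $t>d$, every signing works. Otherwise $D=d$, and $\ln N_0=2\ell\ln d\le404\ln^2d/\omega$. Therefore
\[
\ln\bigl(48e\,\kappa N_0^3d^3\bigr)=O\Bigl(\frac{\ln^2d+\ln\kappa}{\omega}\Bigr)\le\frac{t^2}{1600\,\omega}
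\]
when $C_0$ is large enough. So Lemma~\ref{lem:small} gives the hypothesis of Proposition~\ref{prop:reduce}.
\end{proof}

\begin{proof}[Proof of the last sentence of Theorem~\ref{thm:main}]
Let $\kappa=\binom{k+1}2$ and $n=d_{k-2}$. We may assume that $d$ is large and $\lambda\le1/4$, since otherwise the claim is trivial. We may also assume that $\ln\kappa>d$, since otherwise it follows from \eqref{eq:main}. Use the parameters above with the least square $d'\ge d$ in place of $d$, and with $t=\lceil\lambda d\rceil+\sqrt{d'}$. Then $\omega^2\ge1/2$ and $\ell=O(\ln\ln\kappa)$. By hypothesis,
\[
\ln n\ge\frac{\ln\kappa}{4\log d}\ge(\ell+2)\ln d.
\]
Thus a ball of radius $\ell$ in a codimension two link of $X_0$ has at most $n/d$ vertices. The adjacency matrix of the link is at most $\lambda dI+\frac dn\mathbf 1\mathbf 1^\tp$, so the unsigned ball has spectral radius at most $\lambda d+1$.

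The same holds in every lift of the link, since the walks from a given vertex inside a ball of the lift project injectively to walks inside a ball of the base. Signs do not increase the norm, and $\lambda d+1+\sqrt{d'}\le r_0$. Hence no flaw of scale $0$ can occur at any level of the tower. Proposition~\ref{prop:reduce} gives signings of norm $O(\lambda d+\sqrt d)$, and Fact~\ref{fact:lift} concludes the proof.
\end{proof}

\section{Small Balls}\label{sec:small}

This section proves Lemma~\ref{lem:small}. We first bound the norm of the Gaussian matrix with a loop, and then transfer the bound to graphs. Let $Y=\norm{W+\sqrt d\,E_1}$ and $\phi(u)=u^{3/2}(\sqrt d+u)^{1/2}$. Note that $\phi(t)=t^2/\omega$.

\begin{lemma}\label{lem:goe}
For all $u>0$ we have $\Pr[Y>2\sqrt d+u]\le2d\,e^{-\phi(u)/50}$.
\end{lemma}

\begin{proof}
We have $-\lambda_{\min}(W+\sqrt dE_1)\le\lmax(-W+\sqrt dE_1)$, and $-W$ has the law of $W$. So it suffices to prove the bound $de^{-\phi(u)/50}$ for the largest eigenvalue. If $u\ge\frac32\sqrt d$, Fact~\ref{fact:goe} with $a=u-\sqrt d\ge u/3$ gives the bound $e^{-u^2/36}\le e^{-\phi(u)/50}$.

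Let $u<\frac32\sqrt d$. Pass to the tridiagonal form, and put $\beta_d=0$ and $w=\frac12\sqrt{u(\sqrt d+u)}$. Define $y_{d+1}=\sqrt d+w$ and, for $j=d,\dots,1$,
\[
y_j=\min\bigl\{\sqrt d+w,\ 2\sqrt d+u-\alpha_j-\beta_j^2/y_{j+1}\bigr\}.
\]
We stop as soon as $y_j<\sqrt d$. Suppose that this never happens. Then for every vector $z$ we have $\sqrt d\,z_1^2\le y_1z_1^2$ and $2\beta_jz_jz_{j+1}\le\beta_j^2z_j^2/y_{j+1}+y_{j+1}z_{j+1}^2$. So the quadratic form of $W+\sqrt dE_1$ is at most
\[
\sum_j\bigl(\alpha_j+\beta_j^2/y_{j+1}+y_j\bigr)z_j^2\le(2\sqrt d+u)\norm z^2.
\]

It remains to bound the probability of stopping. For $\sqrt d\le y\le\sqrt d+w$, using $w\ge u/2$,
\[
\frac dy=2\sqrt d-y+\frac{(y-\sqrt d)^2}{y}\le2\sqrt d-y+\frac{w^2}{\sqrt d+w}\le2\sqrt d-y+\frac u2.
\]
Thus $y_j\ge\min\{\sqrt d+w,\ y_{j+1}+u/2-\xi_j\}$, where $\xi_j=\alpha_j+(\beta_j^2-d)/y_{j+1}$. Recall that $\E e^{a(\chi_n^2-n)}\le e^{2na^2}$ for $0\le a\le1/4$. Taking $\zeta=u/6\le\sqrt d/4$, we get that the conditional expectation of $e^{\zeta\xi_j}$ given the earlier steps is at most $e^{3\zeta^2}=e^{\zeta u/2}$.

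If we stop at $j$, let $j'>j$ be the least index with $y_{j'}=\sqrt d+w$. Then $\sum_{i=j}^{j'-1}(\xi_i-u/2)>w$. For a fixed $j'$, the maximal inequality for nonnegative supermartingales shows that this happens for some $j$ with probability at most $e^{-\zeta w}=e^{-\phi(u)/12}$. There are $d$ choices of $j'$.
\end{proof}

\begin{lemma}\label{lem:compare}
In the setting of Lemma~\ref{lem:small}, $\E\Tr(A+\sqrt d\,E_y)^{2p}\le(N+2p)\,\E Y^{2p}$ for all integers $p\ge1$.
\end{lemma}

\begin{proof}
We claim that for every word $P$ in two letters and every vertex $v$,
\begin{equation}\label{eq:word}
0\le\E\,P(A,E_v)_{vv}\le\E\,P(W,E_1)_{11}.
\end{equation}
The middle term counts the closed walks from $v$ that use each edge an even number of times and are at $v$ at certain prescribed times. For each such walk we can pair the steps so that paired steps use the same edge, and record for each pair whether their directions agree. An oriented pairing of this kind, together with the prescribed times, forces the walk to be at the same vertex at various times. Suppose that it splits the times into $c$ classes. At most $d^{c-1}$ walks obey it, since there are at most $d$ choices whenever a new class is first reached. On the other hand, $\E W_{ab}W_{a'b'}=\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'}$. So by Wick's formula the last term of \eqref{eq:word} equals the sum of $d^{c-1}$ over all oriented pairings. This proves the claim.

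Now expand $(A+\sqrt dE_y)^{2p}$ into words, and let $\mu=\E\bigl((W+\sqrt dE_1)^{2p}\bigr)_{11}\le\E Y^{2p}$. By \eqref{eq:word}, the word $A^{2p}$ contributes at most $N\mu$ to the expected trace. Every other word contains $E_y$. By cyclicity and nonnegativity, these words contribute at most
\[
2p\,\E\bigl(\sqrt dE_y(A+\sqrt dE_y)^{2p-1}\bigr)_{yy}\le2p\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Let $a=2\sqrt d+t/2$, $\zeta=t/(200\omega)\ge1$ and $p=\lfloor\zeta a/2\rfloor$. Then $\zeta a/2\le2p\le d^2$. The function $\phi(u)/u$ is increasing and $\phi(t/2)\ge\phi(t)/4$, so $\phi(u)/50\ge2\zeta u$ for $u\ge t/2$. Since $Y^{2p}\le a^{2p}e^{\zeta(Y-a)_+}$, Lemma~\ref{lem:goe} gives
\[
\E Y^{2p}\le a^{2p}\Bigl(1+\int_{t/2}^\infty\zeta e^{\zeta u}\cdot2de^{-2\zeta u}\,du\Bigr)\le3d\,a^{2p}.
\]
By Lemma~\ref{lem:compare} and Markov's inequality, the probability in question is at most
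\[
3d(N+2p)\Bigl(\frac a{a+t/2}\Bigr)^{2p}\le6Nd^3e^{-2pt/(4a)}\le6Nd^3e^{-\zeta t/8}.\qedhere
\]
\end{proof}

\section{Large Balls}\label{sec:large}

This section proves Lemma~\ref{lem:large}. Fix a graph $G$, a sign $\eta$ and a scale $i$, and write $A=\eta A_G$. For $j\ge0$ let
\[
g_j=2^{-j-1}t,\qquad z_j=r_j+g_j,\qquad h_j=g_j/J_j.
\]
Thus $z_j$ is the midpoint of $[r_j,r_{j+1}]$. Let $\tau_j=T_{\ell_j-1}(z_j/r_j)$. We have $z_j/r_j\ge1+2^{-j}\omega^2/6$ and $\ell_j-1\ge199\cdot2^j\ln D/\omega$. Using $\ln(1+u)\ge u/2$ on $[0,1]$ and $2^{j/2}\ge(j+1)/2$, we get
\[
\tau_j\ge\tfrac12\exp\bigl(57\cdot2^{j/2}\ln D\bigr)\ge\tfrac12D^{28(j+1)}.
\]
As $h_j\ge4^{-j}D^{-4}$, it follows that
\begin{equation}\label{eq:errors}
\sum_{j\ge0}\frac{2d}{h_j\tau_j}\le1.
\end{equation}

\subsection{Outliers Contract on Good Sets}

For $v\in S$, let $b$ be the column of $A$ at $v$, restricted to $S\setminus v$. Let $\nu$ be its spectral measure with respect to $A[S\setminus v]$. The first lemma bounds the resolvent on a good set, after removing the part of the spectrum that is too close to the point of evaluation or above it.

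\begin{lemma}\label{lem:resolvent}
If $S$ is $i$-good, $v\in S$ and $\theta\ge z_i$, then
\[
\int_{\lambda\le\theta-h_i}\frac{d\nu(\lambda)}{\theta-\lambda}\le\sqrt d+t+1.
\]
\end{lemma}

\begin{proof}
For $j\le i$ let $M_j=A[(S\cap B_j(v))\setminus v]$, so that $\norm{M_j}\le r_j$. Let $Q_j=b^\tp(z_j-M_j)^{-1}b$. By goodness,
\[
z_0I-(A+\sqrt dE_v)[S\cap B_0(v)]\succeq(z_0-r_0)I.
\]
Evaluate this at the vector that equals $1$ at $v$ and $(z_0-M_0)^{-1}b$ elsewhere. We get $z_0-\sqrt d-Q_0\ge z_0-r_0$, that is, $Q_0\le\sqrt d+t$.

Next let $j\le i$, let $S\cap B_j(v)\subseteq S'\subseteq S$, and let $\nu'$ be the spectral measure of $b$ with respect to $A[S'\setminus v]$. We claim that for all $\theta'\ge z_j$,
\begin{equation}\label{eq:local}
\int_{\lambda\le\theta'-h_j}\frac{d\nu'(\lambda)}{\theta'-\lambda}\le Q_j+\frac{2d}{h_j\tau_j}.
\end{equation}
Put $T(\lambda)=T_{\ell_j-1}(\lambda/r_j)$, and define a polynomial $p$ by
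\begin{equation}\label{eq:poly}
\frac1{\theta'-\lambda}=p(\lambda)+\frac{T(\lambda)}{T(\theta')(\theta'-\lambda)}.
\end{equation}
The degree of $T$ is odd, so $T(\theta')-T(\lambda)$ has the sign of $\theta'-\lambda$. Hence $p\ge0$ on $\mathbb R$.

A walk of length less than $\ell_j$ from a neighbor of $v$ stays in $B_j(v)$. So a polynomial of degree less than $\ell_j$ has the same effect on $b$ whether it is applied to $A[S'\setminus v]$ or to $M_j$. In particular $\int T^2d\nu'=\norm{T(M_j)b}^2\le d$, and $\int|T|\,d\nu'\le d$ by Cauchy--Schwarz. Since $T(\theta')\ge\tau_j$ and $p\ge0$, the left side of \eqref{eq:local} is at most
\[
\int p\,d\nu'+\frac d{h_j\tau_j}=b^\tp p(M_j)b+\frac d{h_j\tau_j}.
\]
Applying \eqref{eq:poly} to $M_j$, and using $\theta'-r_j\ge h_j$, we get $b^\tp p(M_j)b\le Q_j+d/(h_j\tau_j)$. This proves \eqref{eq:local}.

For $j<i$, take $S'=S\cap B_{j+1}(v)$ and $\theta'=z_{j+1}$. The whole spectrum of $M_{j+1}$ is at most $r_{j+1}\le z_{j+1}-h_j$, so $Q_{j+1}\le Q_j+2d/(h_j\tau_j)$. Finally take $j=i$, $S'=S$ and $\theta'=\theta$, and sum the errors using \eqref{eq:errors}.
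\end{proof}

Let $J=J_i$ and $x=\sqrt d+t/4$. For $0\le n\le J$ let $\theta_n=r_{i+1}-nh_i$, so that $\theta_n\ge z_i$. If $S$ is $i$-good, define
\[
w_n(S,v)=\sum_{\psi}\psi(v)^2,
\]
where $\psi$ ranges over the vectors with eigenvalue greater than $\theta_n$ in an orthonormal eigenbasis of $A[S]$. Otherwise put $w_n(S,v)=0$. This is a function of the signing, with values in $[0,1]$.

\begin{lemma}\label{lem:contract}
Let $n<J$ and $v\in S$. Let $\E_v$ denote the average over the signs of the edges between $v$ and $S\setminus v$, with all other signs fixed. Then
\[
\E_v\,w_n(S,v)\le x^{-2}\sum_{u\in S,\ u\sim v}w_{n+1}(S\setminus v,u).
\]
\end{lemma}

\begin{proof}
Edges of $G$ have distinct labels, so the averaging does not affect $M=A[S\setminus v]$. If $S\setminus v$ is not $i$-good, both sides vanish. Otherwise let $P$ be the projection onto the eigenspaces of $M$ with eigenvalues greater than $\theta_{n+1}=\theta_n-h_i$. The sum on the right is $\sum_uP_{uu}=\E_v\norm{Pb}^2$. So it suffices to show that $w_n(S,v)\le x^{-2}\norm{Pb}^2$ whenever $S$ is $i$-good.

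Let $\psi$ be an eigenvector of $A[S]$ with eigenvalue $\mu>\theta_n$, and let $\psi'$ be its restriction to $S\setminus v$. Then $\mu\psi(v)=\langle b,\psi'\rangle$ and $(\mu-M)\psi'=\psi(v)b$. Solve the second equation on the range of $I-P$ and substitute into the first. This gives
\[
\psi(v)\Bigl(\mu-\int_{\lambda\le\theta_n-h_i}\frac{d\nu(\lambda)}{\mu-\lambda}\Bigr)=\langle Pb,\psi'\rangle.
\]
By Lemma~\ref{lem:resolvent}, the expression in parentheses is at least $z_0-(\sqrt d+t+1)=\sqrt d+t/2-1\ge x$. Now square, sum over $\psi$, and apply Bessel's inequality.
\end{proof}

\subsection{Proving Lemma~\ref{lem:large}}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Let $F$ be the flaw of scale $i+1$ at $(G,y,\eta)$, and let $S_0=B_{i+1}(y)$. The repair is as follows.
\begin{enumerate}
\item Choose $v_0\in S_0$ with probability proportional to $w_0(S_0,v_0)$.
\item For $n=0,\dots,J-1$, let $S_{n+1}=S_n\setminus v_n$ and resample the signs of the edges between $v_n$ and $S_{n+1}$. Then choose a neighbor $v_{n+1}\in S_{n+1}$ of $v_n$ with probability proportional to $w_{n+1}(S_{n+1},v_{n+1})$.
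\end{enumerate}
The label is the path $(v_0,\dots,v_J)$, and the size is at most $dJ$.

The repair is well defined. On $F$, the sum $\sum_vw_0(S_0,v)$ is the number of eigenvalues above $r_{i+1}$, which is at least $1$. Later, $w_n(S_n,v_n)$ is positive when $v_n$ is chosen, so by Lemma~\ref{lem:contract} the next weights have a positive sum.

To bound the cost, fix a path. Let $\Phi_n(s')$ be the sum, over $s\in F$, of the probability that the repair started at $s$ chooses $v_0,\dots,v_n$ and is in the state $s'$ when it chooses $v_n$. We claim that, as functions of $s'$,
\[
\Phi_n\le x^{-2n}\,w_n(S_n,v_n).
\]
For $n=0$ this holds because the normalizing sum is at least $1$. Resampling at $v_n$ replaces $\Phi_n$ by $\E_{v_n}\Phi_n$. By induction and Lemma~\ref{lem:contract}, this is at most $x^{-2n-2}\sum_uw_{n+1}(S_{n+1},u)$. The choice of $v_{n+1}$ multiplies it by $w_{n+1}(S_{n+1},v_{n+1})/\sum_uw_{n+1}(S_{n+1},u)$, which proves the claim.

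So every label has $\gamma_\pi\le x^{-2J}$, and there are at most $N_{i+1}d^J$ labels. Since
\[
\ln\frac{x^2}d=2\ln\Bigl(1+\frac t{4\sqrt d}\Bigr)\ge\frac{\omega^2}2\ge\frac1d,
\]
the cost is at most $N_{i+1}e^{-J/d}$.

Finally, the path is self-avoiding, so it has at most $|V(G)|$ vertices. The weights are sums of diagonal entries of eigenprojections of integer matrices. Each such entry is an algebraic number of polynomial degree and bit size, so it is either zero or at least $2^{-\mathrm{poly}}$. It can be computed to any precision in time polynomial in the input size and the number of digits. Hence each choice can be sampled exactly in expected polynomial time.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We begin with the short argument for complete complexes.

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
The top faces are the complements of the $(d-1)$-subsets of the vertex set, so $f$ is a $2$-coloring of these subsets. If $k$ is large, Ramsey's theorem gives a $(d+1)$-set $U$ all of whose $(d-1)$-subsets have the same color. Let $\sigma$ be the complement of $U$. Then $\sigma\in X(k-2)$, and all edges of $X_\sigma$ have the same sign. Choose $\hat\sigma$ above $\sigma$ such that the product of its signs is this sign. By Fact~\ref{fact:lift}, its link consists of two disjoint copies of $X_\sigma$.
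\end{proof}

This argument needs a very large $k$. To get the right dependence on $k$, we use a sparse Ramsey set. A \emph{line} in $[n]^m=\{1,\dots,n\}^m$ is a set of $n$ points that agree in all but one coordinate.

\begin{lemma}\label{lem:ramsey}
For every $t\ge2$ there are $m\le2^{O(t^2)}$, $n$ and $Y\subseteq[n]^m$ such that every line contains at most $2t$ points of $Y$, and every coloring of $Y$ with $2^t$ colors has $t$ points of the same color on one line.
\end{lemma}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:R}, assuming Lemma~\ref{lem:ramsey}]
Adding one new vertex to all top faces raises the dimension by one. It keeps the old links of codimension two, and the new faces of codimension one that omit this vertex have degree $1$. So $R_k(d)$ is nondecreasing in $k$. All signings of a tree have the same spectrum, and large balls in the $d$-regular tree have norm tending to $2\sqrt{d-1}$. Hence $R_k(d)\ge2\sqrt{d-1}\ge\sqrt d$.

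It remains to show that $R_m(2t)\ge t$ for the value of $m$ in Lemma~\ref{lem:ramsey}. We can then take $t=\lfloor c\min\{d,\sqrt{\log k}\}\rfloor$ for a small constant $c$; if this is less than $2$, the previous bound suffices.

Consider the $m$-dimensional complex on the vertex set $([m]\times[n])\sqcup[t]$ whose top faces are
\[
\tau_{y,j}=\{(1,y_1),\dots,(m,y_m),j\},\qquad y\in Y,\ j\in[t].
\]
Its $(m-1)$-faces have degree at most $2t$. Given $f$, color each $y\in Y$ by the vector $(f(\tau_{y,j}))_{j\in[t]}$. Take $t$ points of the same color on a line, and let $\sigma$ be the face formed by their $m-1$ common coordinates. Then $A^f_\sigma$ contains a $t\times t$ submatrix of signs with equal rows, so $\norm{A^f_\sigma}\ge t$.
\end{proof}

We use the following container theorem.

\begin{theorem}[{Campos and Samotij \cite[Theorem A]{CS24}}]\label{thm:containers}
Let $\mathcal H$ be a $t$-uniform hypergraph on a finite set $V$, and let $0<p\le1/(8t^2)$. There are a family $\mathcal S$ of subsets of $V$ of size at most $8t^2p|V|$, and sets $C_S\subseteq V$ for $S\in\mathcal S$, with the following properties.
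\begin{enumerate}
\item Every independent set $U$ satisfies $S\subseteq U\subseteq C_S$ for some $S\in\mathcal S$.
\item For every $S\in\mathcal S$ there is a family $\mathcal G$ of subsets of $C_S$, each of size at least $2$, such that $\sum_{E\in\mathcal G}p^{|E|}\le p|C_S|$ and every edge of $\mathcal H$ inside $C_S$ contains a member of $\mathcal G$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:ramsey}]
Let $\beta=2^{-t}/10$, $a=\beta^3/(16000t^3)$, $u=10a^2$ and $m=\lceil3u^{-t}\rceil=2^{O(t^2)}$. Let $n$ be large, $V=[n]^m$, $q=a/n$ and $\mu=q|V|$. Apply Theorem~\ref{thm:containers} to the hypergraph of $t$-subsets of lines, with $p=\beta^2q/(800t^2)$. The sets in $\mathcal S$ have size at most $\rho=\beta^2\mu/100$. Note that $u=\beta pn/(2t)$.

\emph{The containers are small.} Suppose that $C=C_S$ has at least $\beta|V|$ points. Call a line rich if it contains at least $\beta n/2$ points of $C$. In each direction, at least half of $C$ lies on rich lines, so there are at least $m|C|/(2n)$ rich lines in total. Fix a rich line $L$. A uniformly random $t$-subset of $C\cap L$ contains a given $j$-set with probability at most $(2t/(\beta n))^j=(p/u)^j$, and it always contains a member of $\mathcal G$. Since $u\le1$, the members of $\mathcal G$ inside $L$ satisfy $\sum p^{|E|}\ge u^t$. Each member lies in at most one line. So $p|C|\ge m|C|u^t/(2n)$, which contradicts $mu^t\ge3$ and $pn\le1$. Hence $|C_S|<\beta|V|$ for all $S$.

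\emph{A random set has no large independent subset.} Let $Y_0$ contain each point independently with probability $q$. By the Chernoff bound, the probability that some $S\in\mathcal S$ has both $S\subseteq Y_0$ and $|Y_0\cap(C_S\setminus S)|\ge2\beta\mu$ is at most
\[
\sum_{j\le\rho}\frac{\mu^j}{j!}\,e^{-\beta\mu/3}\le\Bigl(\frac{e\mu}\rho\Bigr)^\rho e^{-\beta\mu/3}\le e^{\beta\mu/5-\beta\mu/3}.
\]
Here we used $\ln(e/\varepsilon)\le2/\sqrt\varepsilon$ for $\varepsilon=\rho/\mu$. So with probability tending to $1$ as $n\to\infty$, every independent subset of $Y_0$ has at most $2\beta\mu+\rho\le3\beta\mu$ points, and also $|Y_0|\ge0.9\mu$.

\emph{Deleting crowded lines.} The expected number of points of $Y_0$ that lie on a line with more than $2t$ points of $Y_0$ is at most $\mu ma^{2t}\le4\cdot10^{-t}\mu\le0.04\mu$. With probability at least $0.8$ there are at most $\mu/5$ such points. Deleting them leaves a set $Y$ with at least $\mu/2$ points. Every $2^t$-coloring of $Y$ has a color class of size at least $5\beta\mu$, and this class is not independent.
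\end{proof}

\section{A Sharper Bound for Graphs}\label{sec:graphs}

This section proves Theorem~\ref{thm:graphs}. We weight signings by determinants, one for each end of the spectrum. The next lemma says that tilting the signs at a vertex by one of these determinants hardly increases the quadratic form that governs the other.

\begin{lemma}\label{lem:tilt}
Let $P,M$ be positive semidefinite $n\times n$ matrices, let $\varphi(y)=(1-y^\tp My)_+^4$, and let $b$ be uniform in $\{\pm1\}^n$. Then, for an absolute constant $C_2$,
\[
\E\bigl[\varphi(b)\,(b^\tp Pb-\Tr P)\bigr]\le C_2\sum_u\bigl(M_{uu}^2\Tr P+M_{uu}P_{uu}\bigr).
\]
\end{lemma}

\begin{proof}
Let $F(y)=\varphi(y)(y^\tp Py-\Tr P)$, and let $g$ be a standard Gaussian vector. The function $\varphi$ is even and log-concave. By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pre73}, for every unit vector $e$ the function $z\mapsto\E[\varphi(g)\mid\langle g,e\rangle=z]$ is even and log-concave. It is therefore nonincreasing in $|z|$, so $\E[\varphi(g)(\langle g,e\rangle^2-1)]\le0$. Diagonalizing $P$ gives $\E F(g)\le0$.

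We now compare $b$ with $g$ by Lindeberg's method. Along each coordinate line, $F$ is $C^3$ and piecewise polynomial. Where $\varphi>0$, Cauchy--Schwarz gives $|(My)_u|\le\sqrt{M_{uu}}$, and so $|\partial_u^j\varphi|=O(M_{uu}^{j/2})$ for $j\le4$. Also $|(Py)_u|\le\sqrt{P_{uu}\,y^\tp Py}$. The Leibniz rule and the AM--GM inequality give
\[
|\partial_u^4F(y)|=O\bigl(M_{uu}^2(y^\tp Py+\Tr P)+M_{uu}P_{uu}\bigr).
\]
Replace the coordinates of $b$ by those of $g$ one at a time, each time expanding $F$ to third order around the hybrid vector $y^\circ$ whose $u$-th coordinate is $0$. The first three moments of $b_u$ and $g_u$ agree, so only the remainders survive. At the point $y^\circ+ze_u$ the form $y^\tp Py$ is at most $2(y^\circ)^\tp Py^\circ+2z^2P_{uu}$, and $\E(y^\circ)^\tp Py^\circ\le\Tr P$. So the $u$-th replacement changes the expectation by $O(M_{uu}^2\Tr P+M_{uu}P_{uu})$.
\end{proof}

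\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Let $x=\sqrt d$ and $r=2x+162C_2/x$. We may assume that $r\le3x$, since bounded $d$ is covered by the trivial bound $d$. Let $A$ be a uniformly random signing of the graph, whose vertex set is $V$. For $K\subseteq V$, let $\Delta^\pm_K=\det(r\mp A[K])^4$ if $r\mp A[K]$ is positive definite, and $\Delta_K^\pm=0$ otherwise. Define
\[
Z(K,L)=\E\bigl[\Delta^+_K\Delta^-_L\bigr].
\]
Then $Z(\emptyset,\emptyset)=1$, and $Z(K,L)=Z(L,K)$ because $-A$ has the law of $A$. We prove by induction on $|K|+|L|$ that
\begin{equation}\label{eq:Z}
Z(K\cup v,L)\ge x^4Z(K,L)\qquad\text{for all }v\notin K.
\end{equation}
This gives $Z(V,V)>0$, and hence a signing of norm less than $r$.

Fix $K$, $L$ and $v$. For $L'\subseteq L$ we have $Z(K,L')>0$ by induction. Let $\E_{L'}$ be the expectation under the distribution on signings proportional to $\Delta_K^+\Delta^-_{L'}$. Let $P$ and $P'$ be the matrices $(r-A[K])^{-1}$ and $(r+A[L'])^{-1}$, restricted to the neighbors of $v$ and padded with zeros. By Cramer's rule, $P_{uu}^4\Delta_K^+=\Delta^+_{K\setminus u}$ for $u\in K$ whenever $\Delta^+_K>0$, and similarly for $P'$. So the induction hypothesis gives
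\begin{equation}\label{eq:moments}
\E_{L'}P_{uu}^4\le x^{-4}\qquad\text{and}\qquad\E_{L'}(P'_{uu})^4\le x^{-4}.
\end{equation}

Let $b$ be the vector of signs at $v$. By the Schur complement formula and Jensen's inequality,
\[
\frac{Z(K\cup v,L)}{Z(K,L)}=\E_L\,(r-b^\tp Pb)_+^4\ge\bigl(r-\E_L\,b^\tp Pb\bigr)_+^4.
\]
By \eqref{eq:moments} we have $\E_L\Tr P\le d/x=x$. So \eqref{eq:Z} follows once we show that
\begin{equation}\label{eq:bias}
\E_L\bigl[b^\tp Pb-\Tr P\bigr]\le162C_2/x.
\end{equation}

If $v\notin L$, then $b$ is uniform and independent of $P$, and the left side is zero. Otherwise take $L'=L\setminus v$ and $M=P'/r$. Then $\Delta^-_L=r^4\varphi(b)\Delta^-_{L'}$, with $\varphi$ as in Lemma~\ref{lem:tilt}. Under $\E_{L'}$ the vector $b$ is uniform and independent of $P$ and $M$. The left side of \eqref{eq:bias} equals
\[
\frac{r^4Z(K,L')}{Z(K,L)}\ \E_{L'}\bigl[\varphi(b)(b^\tp Pb-\Tr P)\bigr].
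\]
By induction, the first factor is at most $(r/x)^4\le81$. By \eqref{eq:moments}, the $L^4$ norms of $M_{uu}$, $P_{uu}$ and $\Tr P$ under $\E_{L'}$ are at most $x^{-2}$, $x^{-1}$ and $x$ respectively. So Lemma~\ref{lem:tilt} and H\"older's inequality bound the second factor by $C_2\,d\cdot2x^{-3}=2C_2/x$. This proves \eqref{eq:bias}.

The statement about $R_1(d)$ follows from the lower bound in Theorem~\ref{thm:R}, since $2\sqrt d-2\sqrt{d-1}=O(1/\sqrt d)$.
\end{proof}

\begin{thebibliography}{BDM24}\small

\bibitem[AI16]{AI16} D. Achlioptas and F. Iliopoulos. Random walks that find perfect objects and the Lov\'asz local lemma. \emph{J. ACM} 63, 2016.

\bibitem[AIS19]{AIS19} D. Achlioptas, F. Iliopoulos and A. Sinclair. Beyond the Lov\'asz local lemma: point to set correlations and their algorithmic applications. \emph{FOCS}, 2019.

\bibitem[AS26]{AS26} E. Akbas and S. Sra. Boolean small-ball inequalities for discrepancy theory. arXiv:2609.20785, 2026.

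\bibitem[BvH16]{BvH16} A. S. Bandeira and R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.

\bibitem[Bei26a]{Bei26a} J. Beiruty. Counterexamples to the Bilu--Linial signing conjecture in every degree $d\ge3$ and an improved upper bound. arXiv:2611.37383, 2026.

\bibitem[Bei26b]{Bei26b} J. Beiruty. An improved bound for Bilu--Linial graph signings in deterministic polynomial time. arXiv:2612.00571, 2026.

\bibitem[BDM24]{BDM24} I. Ben Yaacov, Y. Dikstein and G. Maor. Sparse high dimensional expanders via local lifts. arXiv:2405.19191, 2024.

\bibitem[BL06]{BL06} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26, 2006.

\bibitem[CS24]{CS24} M. Campos and W. Samotij. Towards an optimal hypergraph container lemma. arXiv:2408.06617, 2024.

\bibitem[DS01]{DS01} K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. \emph{Handbook of the Geometry of Banach Spaces}, Vol.~I, 2001.

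\bibitem[DE02]{DE02} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. \emph{J. Math. Phys.} 43, 2002.

\bibitem[JSS26]{JSS26} A. Jadbabaie, A. Saberi and S. Sra. Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855, 2026.

\bibitem[Kat26]{Kat26} T. Kathuria. A walk from free probability to matrix discrepancy III: higher rank Kadison--Singer and spectrally thin trees. arXiv:2609.21279, 2026.

\bibitem[KO18]{KO18} T. Kaufman and I. Oppenheim. Construction of new local spectral high dimensional expanders. \emph{STOC}, 2018.

\bibitem[LR10]{LR10} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15, 2010.

\bibitem[LZ26]{LZ26} F. Lin and H. Zhou. Improved bounds for the Bilu--Linial conjecture via spectral recovery from mixed determinantal polynomials. arXiv:2609.15715, 2026.

\bibitem[LSV05]{LSV05} A. Lubotzky, B. Samuels and U. Vishne. Explicit constructions of Ramanujan complexes of type $\tilde A_d$. \emph{European J. Combin.} 26, 2005.

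\bibitem[MSS15]{MSS15} A. W. Marcus, D. A. Spielman and N. Srivastava. Interlacing families I: bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.} 182, 2015.

\bibitem[MOP20]{MOP20} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. \emph{STOC}, 2020.

\bibitem[MT10]{MT10} R. A. Moser and G. Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM} 57, 2010.

\bibitem[NS16]{NS16} R. Nenadov and A. Steger. A short proof of the random Ramsey theorem. \emph{Combin. Probab. Comput.} 25, 2016.

\bibitem[Nil91]{Nil91} A. Nilli. On the second eigenvalue of a graph. \emph{Discrete Math.} 91, 1991.

\bibitem[Pr\'e73]{Pre73} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.

\bibitem[RS21]{RS21} M. Ravichandran and N. Srivastava. Asymptotically optimal multi-paving. \emph{Int. Math. Res. Not.}, 2021.

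\bibitem[Tro84]{Tro84} H. F. Trotter. Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H{o}. \emph{Adv. Math.} 54, 1984.

\bibitem[Xu26]{Xu26} Z. Xu. A 3-regular counterexample to the Bilu--Linial signing conjecture. arXiv:2609.15591, 2026.

\end{thebibliography}
\end{document}
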